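\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\renewcommand{\thesection}{\Roman{section}}
\newtheorem{Definition}{Definition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tl}{\tilde}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\kb}[2]{|#1\rangle\langle #2|}

\title{The undecidability of coherent state preparation:\\
Delimiting the conversion order and its second laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Janzing, Wocjan, Zeier, Geiss and Beth proved that a resource and a heat bath can prepare a stationary state, such as a cold qubit, if and only if a covariant Gibbs-preserving channel can. We determine how far this theorem extends. For a target of full rank, their criterion is correct for all resources exactly when the target is stationary. For \emph{every} other such target, even a single fixed qubit state, no algorithm decides which resources can prepare it. This remains so at a fixed accuracy that depends only on the target. Hence single-copy thermal operations have no complete computable family of second laws, and no computable function bounds the size of the required bath. The best fidelity with which a resource prepares a fixed, generic pure qubit state is uncomputable as well.
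\end{abstract}

\section{Introduction}

A quantum device has to be initialized before it can work. Its memory must be cooled, and its clocks and phase references must be put into superpositions of different energies. Both tasks consume something that is out of equilibrium. One would like a rule which inspects a given source and tells whether it is good enough.

For cooling, such a rule was found by Janzing, Wocjan, Zeier, Geiss and Beth \cite{J}. They introduced the \emph{conversion order}, now called convertibility under thermal operations. They showed that a stationary target can be prepared if and only if a covariant Gibbs-preserving channel produces it, and deduced that cooling a qubit is a problem of hypothesis testing. Targets with coherence between energy levels were left open.

The stationary case has since been developed in detail \cite{HO,BH,WG,LB,WRTT}. For coherent states, many necessary conditions are known \cite{LKJR,CSHO}, and the criterion of \cite{J} has been turned into a semidefinite program and a complete family of entropic conditions \cite{Gour}. The criterion is sufficient for conversions of a qubit into a qubit \cite{CSHO}, but Ding, Ding and Hu found qutrit states for which it is not \cite{DDH}; see \cite{CS,Al} for recent work on this gap. The problem has been solved with correlated catalysts \cite{ST} and in the limit of many copies \cite{YIS}. The original question, about a single copy, has remained open.

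We answer it in the negative, for each target of full rank separately. Fix any such target that is not stationary. From a Turing machine we compute a resource which prepares the target exactly if the machine halts, and which misses it by a fixed distance otherwise. In both cases the criterion of \cite{J} is satisfied. So the criterion fails for every such target, and no computable condition can replace it. The undecidability comes from the theorem $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}. Our work consists in encoding it into the preparation of one fixed state.

It may be surprising that a qubit suffices, since its state holds only three real numbers. The reason is as follows. After the interaction, the event `the qubit is in its ground state' is a projection $p$ on resource and bath. If the resource is a ladder of degenerate levels, then extracting all of its coherence ties the block of $p$ on each level to the block on the next one. At finite temperature, a transition and its reverse have weights that differ by a Boltzmann factor, and this forces $p$ to be block diagonal. Every block is then a projection itself, and each rung of the ladder imposes a quadratic equation of our choice on it. The bath has to solve all these equations at once.

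Sections II and III recall the framework and rewrite it in the Heisenberg picture. Section IV constructs the ladder and treats pure qubit states. Section V contains the main result, Theorem \ref{main}. Sections VI--VIII draw consequences and compare them with earlier work. The reduction from nonlocal games to quadratic equations is in the appendix.

\section{Thermodynamic background}

All Hilbert spaces are finite dimensional, and the inverse temperature $0<\beta<\infty$ is fixed. A system with Hamiltonian $H$ has the equilibrium state $\gamma=e^{-\beta H}/\Tr e^{-\beta H}$, which determines $H$ up to a constant. Hamiltonians add under composition. An operator is \emph{stationary} if it commutes with the Hamiltonian, and a stationary unitary is called \emph{allowed}. We use the terminology of \cite{J}.

\begin{Definition}
An {\bf object} is a pair $O=(\rho,\gamma)$ of a state and an equilibrium state on a space $\cH$. Let $\tl O=(\tl\rho,\tl\gamma)$ be an object on $\tl\cH$. An {\bf output} of $O$ is a state
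\[
\Tr_{12}\big(U(\rho\otimes\tau\otimes\tl\gamma)U^*\big)
\]
on $\tl\cH$, where $\tau$ is the equilibrium state of an arbitrary system (the {\bf environment}) and $U$ is allowed. We write $O\geq\tl O$ if $\tl\rho$ is a limit of outputs of $O$.
\end{Definition}

Call a channel $G$ from $\cH$ to $\tl\cH$ \emph{admissible} if $G(\gamma)=\tl\gamma$ and $G([H,\cdot\,])=[\tl H,G(\cdot)]$. The result we start from is the following.

\begin{Theorem}[\cite{J}, Theorems 4 and 6]\label{old}
If $O\geq\tl O$, there is an admissible channel with $G(\rho)=\tl\rho$. The converse holds if $\rho$ or $\tl\rho$ is stationary.
\end{Theorem}

Whenever we speak of algorithms, all matrices have algebraic entries, so that they can be handled exactly. We use Tarski's theorem \cite{Ta}: first-order statements about real numbers with algebraic parameters are decidable, and a first-order property that has a real solution has an algebraic one.

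\section{The model}

It is convenient to follow the observables of the target backwards in time. Let $\cB$ be the space of an environment with equilibrium state $\tau$, and $H_{\rm tot}$ the Hamiltonian of $\cH\otimes\cB$. For $Y$ on $\cH$ and $z$ on $\cH\otimes\cB$ put
\[
\langle Y,z\rangle:=\Tr\big((Y\otimes\tau)z\big),\qquad
\varphi(z):=\langle\gamma,z\rangle,\qquad
\|z\|_\varphi:=\varphi(z^*z)^{1/2}.
\]
The plain symbol $\|\cdot\|$ is the operator norm. Tensor factors $1$ are often omitted.

\begin{Definition}
A {\bf process} is a unital $*$-homomorphism $\pi$ from the operators on $\tl\cH$ to those on some $\cH\otimes\cB$ with $[H_{\rm tot},\pi(z)]=\pi([\tl H,z])$.
\end{Definition}

\begin{Lemma}\label{heis}
A state $\sigma$ is an output of $O$ if and only if there is a process with $\Tr(\sigma z)=\langle\rho,\pi(z)\rangle$ for all $z$. Every process satisfies $\varphi(\pi(z))=\Tr(\tl\gamma z)$.
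\end{Lemma}

\begin{proof}
Given $U$, count the target system as part of the environment and set $\pi(z)=U^*(1\otimes z)U$. Conversely, $\pi$ identifies $\cH\otimes\cB$ with a product $\mathcal K\otimes\tl\cH$ on which $\pi(z)=1\otimes z$. The operator $H_{\rm tot}-\pi(\tl H)$ commutes with the range of $\pi$, so it acts on $\mathcal K$ alone. This gives the last claim. It also shows that swapping the factor $\tl\cH$ with the target system is allowed, and this swap has the output $\sigma$.
\end{proof}

Fix an energy $\omega>0$ and put $\lambda:=e^{-\beta\omega}$. An operator has \emph{degree} $k$ if its commutator with the Hamiltonian is $k\omega$ times itself. If the target is a qubit with gap $\omega$, a process is the same as an operator $v=\pi(\kb10)$ of degree one with
\[
v^2=0,\qquad v^*v+vv^*=1 .
\]
We then speak of the \emph{qubit process} $v$. By Lemma \ref{heis}, $\varphi(v^*v)=1/(1+\lambda)$.

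An operator $z$ of degree $k$ satisfies $(\gamma\otimes\tau)z=\lambda^kz(\gamma\otimes\tau)$. Hence, for every $y$,
\begin{equation}\label{kms}
\|z^*\|_\varphi^2=\lambda^k\|z\|_\varphi^2,\qquad
\|zy\|_\varphi\leq\|z\|\,\|y\|_\varphi,\qquad
\|yz\|_\varphi\leq\lambda^{-k/2}\|z\|\,\|y\|_\varphi .
\end{equation}
If $Y$ is Hermitian and $\pm Y\leq\gamma$, the Cauchy--Schwarz inequality gives $|\langle Y,z\rangle|\leq\|z\|_\varphi$.

Our impossibility statements must be uniform in all dimensions. We prove them by contradiction, assuming a sequence of counterexamples along which resource, environment and process may all vary. We write $x\approx y$ if $\|x-y\|_\varphi\to0$ along the sequence, and likewise for numbers. The operators involved have bounded norm and bounded degree, and the sums have a bounded number of terms. By (\ref{kms}), the relation $\approx$ is then preserved by sums, products and adjoints.

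Let $\chi$ be the indicator function of $(1/2,1]$. On $[0,1]$ we have $(\chi(s)-s)^2\leq s-s^2$. So if $0\leq h\leq1$ and $\varphi(h-h^2)\approx0$, then $h$ is close to a projection: $\chi(h)\approx h$. Processes can be rounded in the same way.

\begin{Lemma}\label{round}
Let $\Pi$ be a stationary projection and $v$ a partial isometry of degree one with $v^2=0$ and $v^*v+vv^*\approx\Pi$. Add a qubit with gap $\omega$ to the environment. Then there is $v'\approx v$ of degree one with $v'^2=0$ and $v'^*v'+v'v'^*=\Pi$.
\end{Lemma}

\begin{proof}
We have $\Pi v^*v\Pi\approx v^*v$, hence $p':=\chi(\Pi v^*v\Pi)\approx v^*v$ and $y:=(\Pi-p')vp'\approx v$. Let $y=y_0|y|$ be the polar decomposition and $v_1:=y_0\chi(y^*y)$. This is a partial isometry of degree one from a subspace of the range of $p'$ into the range of $\Pi-p'$. Since $(\chi(s)-\sqrt s)^2\leq2(s-s^2)$, we get $v_1\approx y$. The stationary projection $\Pi':=\Pi-v_1^*v_1-v_1v_1^*$ therefore satisfies $\Pi'\approx0$. Take $v':=v_1\otimes1+\Pi'\otimes\kb10$.
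\end{proof}

\section{Including the environment in a computation}

We first describe the equations that the environment will be asked to solve. Their number must not grow with the Turing machine, since otherwise the accuracy would deteriorate. Below, $\tr$ denotes a tracial state (the normalized trace on matrix factors), and $\|z\|_2:=\tr(z^*z)^{1/2}$.

\begin{Lemma}\label{eqs}
There are constants $r$ and $\delta_0>0$ and an algorithm which maps a Turing machine $M$ to an integer $D$ and traceless Hermitian $A_1,\dots,A_r\in M_{9D}$ with $\|A_i\|\leq1$, such that:
\begin{enumerate}
\item[(a)] If $M$ halts, some $M_{9D}\otimes M_n$ contains a projection $e$ with $\tr e=1/9$ and $eA_ie=0$ for all $i$.
\item[(b)] If $M$ does not halt, then for every finite dimensional $C^*$-algebra $\cN$ with a tracial state and every projection $e\in M_{9D}\otimes\cN$,
\[
|\tr e-1/9|+\sum_i\|eA_ie\|_2\geq\delta_0 .
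\]
\end{enumerate}
\end{Lemma}

We postpone the proof to the appendix. The next lemma converts these equations into a statement about the population and the coherence of one qubit with gap $\omega$. As usual, $\sigma_z=\kb00-\kb11$ and $\sigma_x=\kb01+\kb10$.

\begin{Lemma}\label{ladder}
Fix $\lambda$. There are a constant $\delta_1>0$ and an algorithm which maps $M$ to a system $\cR$ with $2r+4$ energy levels, real numbers $b,c$, and Hermitian operators $B,C$ on $\cG:=\cR\otimes\C^2$. Here $B$ is stationary and traceless, $C$ is a sum of terms of degree $\pm1$, and $\pm B,\pm C\leq\gamma_\cG$. Moreover:
\begin{enumerate}
\item[(a)] There is an admissible channel $G_0$ from $\cG$ to the qubit with $G_0(B)=b\sigma_z$ and $G_0(C)=c\sigma_x$.
\item[(b)] If $M$ halts, one can take $G_0(Y)=\Tr_{\cR\otimes\C^n}\big(U_0(Y\otimes 1/n)U_0^*\big)$, where $\C^n$ has zero Hamiltonian and $U_0$ is allowed.
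\item[(c)] Every qubit process $v$ on $\cG$ satisfies
\[
F(v):=\big(\langle B,v^*v\rangle-b\big)-\big(\re\langle C,v\rangle-c\big)\geq0 .
\]
If $M$ does not halt, then $F(v)\geq\delta_1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
\emph{Construction.} Put $L:=2r+2$. Choose a rational $0<\kappa\leq1/2$ so small that
\begin{equation}\label{theta}
\theta^2\lambda<1,\qquad\text{where }\theta:=\Big(\frac{1+\kappa}{1-\kappa}\Big)^L .
\end{equation}
Let $S_i:=(1+\kappa A_i)^{1/2}$ for $1\leq i\leq r$ and $S_0:=S_{r+1}:=1$.

The system $\cR$ has the energies $k\omega$ for $-1\leq k\leq L$, with multiplicity $d_k=D$ for even $k$ and $d_k=8D$ for odd $k$. So $\cG$ has levels $-1,0,\dots,L,L+1$ of dimensions $8D,9D,\dots,9D,D$. Let $E_k$ project onto level $k$. The weight $\varphi(E_0)$ does not depend on $M$. Identify level $0$ with $\C^{9D}$, and let $J_k$ be a partial isometry from level $0$ onto level $k$ for $0\leq k\leq L$, with $J_0=E_0$. On level $0$ define
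\[
a_{2i}:=S_i^{-1},\qquad a'_{2i}:=S_{i+1}^{-1},\qquad a_k:=a_k':=1\quad(k\text{ odd}).
\]
For a qubit process $v$ write $p:=v^*v$ and $q:=vv^*=1-p$, and put
\begin{equation}\label{F0}
F_0(v):=\sum_{k=0}^{L-1}\|vJ_ka_k-qJ_{k+1}a_k'\|_\varphi^2+\varphi(qE_{-1})+\varphi(pE_{L+1})\ \geq\ 0 .
\end{equation}
Since $qv=v$, the $k$-th summand equals
\begin{equation}\label{expand}
\varphi(a_kJ_k^*pJ_ka_k)+\varphi\big(a_k'J_{k+1}^*(1-p)J_{k+1}a_k'\big)-2\re\varphi(a_k'J_{k+1}^*vJ_ka_k).
\end{equation}
Thus $F_0={\rm const}+\langle B_0,p\rangle-\re\langle C_0,v\rangle$, with a stationary Hermitian $B_0$ and
\[
C_0:=2\sum_k\big(J_ka_k\gamma_\cG a_k'J_{k+1}^*+\text{h.c.}\big).
\]
Because $\varphi(p)=1/(1+\lambda)$, we may subtract a multiple of $\gamma_\cG$ to make $B_0$ traceless. The eigenvalues of $\gamma_\cG$ agree up to the factor $\lambda^{L+2}$. Hence there is a rational $s>0$, independent of $M$, such that $B:=sB_0$ and $C:=sC_0$ obey the stated bounds. Put $c:=sL\varphi(E_0)$ and choose $b$ so that $F=sF_0$.

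\emph{Parts (a) and (b).} For (a) let $e$ be the scalar $1/9$. For (b) let $e$ be the projection of Lemma \ref{eqs}(a), with environment $\C^n$. In both cases define
\[
p_{2i}:=S_ieS_i,\qquad v_{2i}:=S_{i+1}eS_i,\qquad p_{2i-1}:=v_{2i-1}:=1-S_ieS_i,
\]
\[
\hat p:=E_{-1}+\sum_{k=0}^{L}J_kp_kJ_k^*,\qquad \hat v:=\sum_{k=0}^{L-1}J_{k+1}v_kJ_k^* .
\]
We have $\tr(eA_i)=0$ in both cases, so $\tr p_k$ is $1/9$ for even $k$ and $8/9$ for odd $k$. This gives $\varphi(\hat p)=1/(1+\lambda)$. Insert $\hat p,\hat v$ for $p,v$ in (\ref{expand}). Each of the three expectations becomes $\varphi(E_0)\tr p_k$. So the expanded form of $F_0$ vanishes and $\langle C_0,\hat v\rangle=L\varphi(E_0)$. That is, $\langle B,\hat p\rangle=b$ and $\langle C,\hat v\rangle=c$.

For (a), let the adjoint of $G_0$ send $\kb00,\kb11,\kb10$ to $\hat p,1-\hat p,\hat v$. This map is unital and covariant. Its Choi matrix is a direct sum of positive diagonal blocks and the blocks
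\[
\begin{pmatrix}p_k&v_k^*\\ v_k&1-p_{k+1}\end{pmatrix}
=\frac19\begin{pmatrix}S_i\\S_{i+1}\end{pmatrix}\begin{pmatrix}S_i&S_{i+1}\end{pmatrix}\ \ (k=2i),
\qquad
\begin{pmatrix}p_k&p_k\\p_k&p_k\end{pmatrix}\ \ (k\text{ odd}),
\]
which are positive too. So $G_0$ is admissible. By covariance, $G_0(B)$ is diagonal and $G_0(C)$ is off-diagonal, and their entries were just computed.

For (b), the equations $eA_ie=0$ say that $eS_i^2e=e$. Hence each $p_k$ is a projection, $v_k^*v_k=p_k$ and $v_kv_k^*=1-p_{k+1}$. Add to $\hat v$ an isometry from level $-1$ onto the range of $1-e$ in level $0$, and one from the range of $e$ in level $L$ onto level $L+1$. The dimensions match, and $\langle C,\hat v\rangle$ is unchanged. The result is a qubit process $v$ with $v^*v=\hat p$. In each level $k\leq L$, both $\hat p$ and $1\otimes\kb00$ have rank $d_kn$, and both vanish on level $L+1$. So there is a stationary partial isometry $U'$ from the range of the first onto the range of the second. Then $U_0:=U'+(1\otimes\kb10)U'v^*$ is allowed and $U_0^*(1\otimes\kb10)U_0=v$.

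\emph{Part (c).} Suppose that $F_0(v)\approx0$ along a sequence of non-halting machines and processes. Put $p_{jk}:=J_j^*pJ_k$ for $0\leq j,k\leq L$. This operator has degree $k-j$. By (\ref{F0}), $vJ_ka_k\approx qJ_{k+1}a_k'$. Multiplying this by the adjoint of the same relation for $j$ gives
\begin{equation}\label{shift}
a_jp_{jk}a_k\approx a_j'(\delta_{jk}-p_{j+1,k+1})a_k'\qquad(0\leq j,k<L).
\end{equation}
For $j=k$ we obtain by induction
\begin{equation}\label{diag}
p_{2i,2i}\approx S_ip_{00}S_i,\qquad p_{2i-1,2i-1}\approx1-S_ip_{00}S_i .
\end{equation}
In particular $p_{LL}\approx p_{00}$.

We claim that the blocks with $j\neq k$ are negligible. By (\ref{F0}), $E_{-1}pJ_k=-E_{-1}qJ_k\approx0$ and $E_{L+1}pJ_k\approx0$. So $p^2=p$ yields
\[
h_k:=\varphi(p_{kk}-p_{kk}^2)\approx\sum_{j\neq k}\|p_{jk}\|_\varphi^2 .
\]
Each application of (\ref{shift}) changes the norm of an off-diagonal block by a factor of at most $(1+\kappa)/(1-\kappa)$, up to $o(1)$. Together with the first identity in (\ref{kms}), this gives for $1\leq j\leq L$
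\[
\|p_{j0}\|_\varphi^2\leq\theta^2\|p_{L,L-j}\|_\varphi^2+o(1)=\theta^2\lambda^j\|p_{L-j,L}\|_\varphi^2+o(1).
\]
Summing over $j$ we find $h_0\leq\theta^2\lambda h_L+o(1)$. But $h_L\approx h_0$, so (\ref{theta}) forces $h_0\approx0$. Hence $p_{j0}\approx0$ for all $j\geq1$. By (\ref{shift}) and by taking adjoints, all off-diagonal blocks are $\approx0$, as claimed. Therefore $p_{kk}^2\approx p_{kk}$ for all $k$.

Let $e:=\chi(p_{00})\approx p_{00}$. This projection is stationary and lives on level $0$. So it belongs to $M_{9D}\otimes\cN$, where $\cN$ is the commutant of $\tau$. On $\cN$ the state $\tau$ is tracial, and on $M_{9D}\otimes\cN$ we have $\varphi=\varphi(E_0)\tr$. By (\ref{diag}),
\[
\kappa\,S_i\,eA_ie\,S_i=(S_ieS_i)^2-S_ieS_i\approx0,
\]
so $\|eA_ie\|_2\to0$. Consequently $\tr(S_ieS_i)\approx\tr e$. Summing over the levels,
\[
\varphi(p)\approx\varphi(E_{-1})+\varphi(E_0)\Big(\sum_{k\text{ even}}\lambda^k\tr e+\sum_{k\text{ odd}}\lambda^k(1-\tr e)\Big),
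\]
with $0\leq k\leq L$. The left side is $1/(1+\lambda)$. The right side takes this value at $\tr e=1/9$, and its slope $\varphi(E_0)(1+\lambda^{L+1})/(1+\lambda)$ is a nonzero constant. Hence $\tr e\to1/9$, which contradicts Lemma \ref{eqs}(b).
\end{proof}

This already settles the coherent analogue of reliable erasure. The largest probability with which a resource can put a qubit into $|0\rangle$ is given by a hypothesis test \cite{J}, and is thus computable. An arbitrarily small tilt of $|0\rangle$ changes this.

\begin{Theorem}\label{pure}
Fix a qubit with positive gap and $|\phi\rangle=\cos\vartheta\,|0\rangle+\sin\vartheta\,|1\rangle$, where $0<\vartheta<\pi/2$, $\vartheta\neq\pi/4$, and $\lambda$ and $\cos\vartheta$ are algebraic. Let $f(O)$ be the supremum of $\langle\phi|\sigma|\phi\rangle$ over the outputs $\sigma$ of $O$. There is $\delta>0$ such that no algorithm computes $f(O)$ to within $\delta$ for all $O$.
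\end{Theorem}

\begin{proof}
Take $O=(\rho,\gamma_\cG)$ with
\[
\rho:=\gamma_\cG+\tfrac13\cos2\vartheta\,(\cos2\vartheta\;C-\sin2\vartheta\;B).
\]
This is a state of full rank. A qubit process $v$ achieves the fidelity
\[
\sin^2\vartheta+\cos2\vartheta\,\langle\rho,v^*v\rangle+\sin2\vartheta\,\re\langle\rho,v\rangle
=f_M-\tfrac13\cos^22\vartheta\,\sin2\vartheta\;F(v),
\]
where $f_M$ is computable from $b$ and $c$. By Lemma \ref{ladder}, $f(O)=f_M$ if $M$ halts. Otherwise $f(O)$ is smaller than $f_M$ by at least a fixed amount.
\end{proof}

\section{Arbitrary coherent targets}

Now we prescribe the whole target state, in any dimension. The resource will consist of a copy of the target state with a little coherence removed, and a ladder which has to supply the missing part. We must prevent the copy from helping the ladder. To this end we look for a qubit inside the target that the copy cannot vacate without losing coherence. The argument uses minimal invariant subspaces, as in the structure theory of channels that preserve given states \cite{KI}.

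\begin{Lemma}\label{rigid}
Let $w\neq0$ be a partial isometry of degree one on $\tl\cH$. There is a stationary projection $0\neq P\leq w^*w$ such that, with $Q:=wPw^*$:
\begin{enumerate}
\item[(i)] $PQ=0$ and $(P+Q)w(P+Q)=wP$.
\item[(ii)] Every unital completely positive map $\Psi$ on the operators of $\tl\cH$ with $\Psi(w)w^*w=w$ satisfies $\Psi(P)\geq P$ and $\Psi(Q)\geq Q$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $R:=w^*w$. Throughout, $\Psi(z)=\sum_KK^*zK$ ranges over the maps in (ii). Write $\Psi(z)=V^*(z\otimes1)V$ with an isometry $V$. For $\xi$ in the range of $R$, the vector $V^*(w\otimes1)V\xi=w\xi$ has the same norm as $\xi$. This forces $(R\otimes1)V\xi=V\xi$ and $(w\otimes1)V\xi=Vw\xi$. In terms of Kraus operators,
\begin{equation}\label{kraus}
KR=RKR,\qquad wKR=Kw .
\end{equation}

Call a stationary projection $T$ \emph{stable} if $KT=TKT$ for all Kraus operators of all such $\Psi$. Then $\Psi(T)T=T$, so
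\begin{equation}\label{sub}
\Psi(T)-T=(1-T)\Psi(T)(1-T)\geq0 .
\end{equation}
By (\ref{kraus}), $R$ is stable. Let $P\leq R$ be a minimal nonzero stable projection. By (\ref{kraus}), $w$ intertwines the Kraus operators on the ranges of $P$ and $Q$. So $Q$ is minimal stable as well, and (ii) follows from (\ref{sub}).

For (i) we use the following fact. Let $T$ be minimal stable and $h=ThT$ stationary and Hermitian, with $T\Psi(h)T\geq h$ for all $\Psi$. Then $h$ is a multiple of $T$. Indeed, if $\xi$ is a top eigenvector of $h$ in the range of $T$, then $\sum_K\langle K\xi,hK\xi\rangle\geq\langle\xi,h\xi\rangle$. So every $K\xi$ lies in the top eigenspace, which is therefore stable.

Apply this to $T=Q$ and $h=QRQ$, noting that $Q\Psi(h)Q=Q\Psi(R)Q\geq h$. Thus $h$ is a multiple of $Q$, and so $Q\Psi(R)Q=Q\Psi(h)Q=h=QRQ$. By (\ref{sub}) for $R$, this means $RK(1-R)Q=0$ for all $K$. Together with (\ref{kraus}) we get $wKQ=KwQ$, and therefore
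\[
w^jKP=Kw^jP\qquad(j=0,1,2).
\]
For $0\leq i<j\leq2$ put $z:=P(w^*)^iw^jP$. The last equation gives $P\Psi(z)P=z$, and the Kadison--Schwarz inequality gives $P\Psi(z^*z)P\geq z^*z$. So $z^*z$ is a multiple of $P$. But $z$ raises the energy, so it annihilates the vectors of highest energy in the range of $P$. Hence $z=0$. The three cases give $PwP=0$, $PwQ=0$ and $QwQ=0$. The first one implies $PQ=0$, and (i) follows.
\end{proof}

We can now state the main result.

\begin{Theorem}\label{main}
Let $\tl O=(\tl\rho,\tl\gamma)$ have algebraic entries, with $\tl\rho$ of full rank and $[\tl\rho,\tl\gamma]\neq0$. There are a constant $\delta>0$ and an algorithm which maps a Turing machine $M$ to an object $O_M=(\rho,\gamma)$ of full rank, with a bounded number of distinct energy levels, such that:
\begin{enumerate}
\item[(a)] For every $M$ there is an admissible channel with $G(\rho)=\tl\rho$.
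\item[(b)] If $M$ halts, then $\tl\rho$ is an output of $O_M$.
\item[(c)] If $M$ does not halt, then $\|\sigma-\tl\rho\|_1\geq\delta$ for every output $\sigma$ of $O_M$.
\end{enumerate}
\end{Theorem}

\begin{proof}
\emph{Construction.} Choose $\omega>0$ such that the component $X$ of $\tl\rho$ of degree one is nonzero. In the polar decomposition $X=w|X|$, the factor $|X|$ is stationary and $w$ has degree one. Take $P,Q$ from Lemma \ref{rigid}. Properties (i) and (ii) are first-order, so $P$ can be chosen algebraic.

Let $\cP$ be the range of $P$. Identify the range of $P+Q$ with $\C^2\otimes\cP$ by $|0\rangle\otimes\xi=\xi$ and $|1\rangle\otimes\xi=w\xi$. This is the composition of a qubit with gap $\omega$ and a system with equilibrium state $\gamma_\cP$. Put $g:=\Tr(\tl\gamma(P+Q))$.

Take $\cR,B,C,G_0$ from Lemma \ref{ladder}. On $\cR\otimes\tl\cH$ let $\gamma_1:=\gamma_\cR\otimes\tl\gamma$ and $\Pi:=1\otimes(P+Q)$. The range of $\Pi$ is $\cG\otimes\cP$, and $\gamma_1\Pi=g\,\gamma_\cG\otimes\gamma_\cP$. Define
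\[
\hat C:=g\,C\otimes\gamma_\cP,\qquad
\rho_0:=\gamma_1(4-2\Pi)+g\,B\otimes\gamma_\cP,\qquad
\rho_1:=\eta\rho_0+\epsilon\hat C .
\]
Here $0<\epsilon<\eta$ are rational, $\eta$ is fixed with $4\eta\tl\gamma<\tl\rho$, and $\epsilon$ will be fixed below. On the range of $\Pi$ we have $\gamma_1\leq\rho_0\leq3\gamma_1$, and on its complement $\rho_0=4\gamma_1$. Hence $0<\rho_1\leq4\eta\gamma_1$. The channel
\[
G_1(Y):=(G_0\otimes{\rm id}_\cP)(\Pi Y\Pi)+\Tr_\cR\big((1-\Pi)Y(1-\Pi)\big)
\]
from $\cR\otimes\tl\cH$ to $\tl\cH$ is admissible, so $\rho':=\tl\rho-G_1(\rho_1)>0$. The operator $G_1(\rho_1)$ is determined by $b$ and $c$, whichever $G_0$ is used. We define $O_M$ by
\[
\cH:=\tl\cH\oplus(\cR\otimes\tl\cH),\qquad
\gamma:=\epsilon\tl\gamma\oplus(1-\epsilon)\gamma_1,\qquad
\rho:=\rho'\oplus\rho_1 .
\]
Operators on the second summand are extended by zero.

\emph{Parts (a) and (b).} For (a), apply the identity to the first diagonal block and $G_1$ to the second, and add the results. For (b), note that $\cH=(\C\oplus\cR)\otimes\tl\cH$ is a composed system. Let $U$ act on $\cH\otimes\C^n$ as $U_0\otimes1_\cP$ on the range of $\Pi$ and as the identity elsewhere. Then $z\mapsto U^*(1\otimes z)U$ is a process with output $\rho'+G_1(\rho_1)=\tl\rho$.

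\emph{Part (c).} We show that (c) holds with $\delta=\epsilon^2$ for every sufficiently small $\epsilon$. Otherwise there are a sequence $\epsilon\to0$, non-halting machines, and processes $\pi$ whose outputs are within $\epsilon^2$ of $\tl\rho$. Let $J$ be the inclusion of the first summand of $\cH$ and
\[
\Psi(z):=\Tr_\cB\big((1\otimes\tau)J^*\pi(z)J\big).
\]
This map is unital, completely positive and covariant. For $\|z\|\leq1$ our assumption gives
\begin{equation}\label{balance}
\big|\Tr\big(\rho'(\Psi(z)-z)\big)+\langle\rho_1,\pi(z)\rangle-\Tr\big(G_1(\rho_1)z\big)\big|\leq\epsilon^2 .
\end{equation}

First take $z=w$. The component of $\rho'$ of degree one is $wh$ with $h:=|X|-\epsilon c(1+\lambda)\tl\gamma P$. Since $|c|\leq1$ and $P\leq w^*w$, we have $h\geq|X|/2$ for small $\epsilon$. As $\Psi(w)$ is a contraction of degree one,
\[
d:=\re\Tr\big(\rho'(w-\Psi(w))\big)=\Tr h-\re\Tr\big(hw^*\Psi(w)\big)
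\geq\tfrac12\Tr\big(h\,|\Psi(w)-w|^2\big)\geq0 .
\]
(This is the monotonicity of the trace norm of a mode \cite{MS}, with a remainder.) Now (\ref{balance}) implies $|\epsilon(\re\langle\hat C,\pi(w)\rangle-gc)-d|\leq\epsilon^2$. Therefore
\begin{equation}\label{coh}
\re\langle\hat C,\pi(w)\rangle\geq gc-\epsilon ,
\end{equation}
and also $d\to0$. The latter shows that every limit point of the maps $\Psi$ satisfies $\Psi(w)w^*w=w$. These maps lie in a fixed compact set, so Lemma \ref{rigid} gives $\Psi(P)\geq P-o(1)$ and $\Psi(Q)\geq Q-o(1)$.

Next take $z=P$ and $z=P+Q$ in (\ref{balance}) and divide by the constant $\eta$. With $\Pi_1:=\pi(P+Q)$ we obtain
\begin{align}
\langle\rho_0,\pi(P)\rangle&\leq g\Big(\frac2{1+\lambda}+b\Big)+o(1),\label{pop}\\
\langle\rho_0,\Pi_1\rangle&\leq\Tr(\rho_0\Pi)+o(1).\label{pop2}
\end{align}
Put $\alpha:=\langle\gamma_1\Pi,1-\Pi_1\rangle\geq0$ and $\alpha':=\langle\gamma_1(1-\Pi),\Pi_1\rangle\geq0$. By Lemma \ref{heis}, $\varphi(\Pi_1)=g=\Tr(\gamma_1\Pi)$. Since $\|\gamma-\gamma_1\|_1=2\epsilon$, this gives $\alpha\approx\alpha'$. On the other hand, the bounds on $\rho_0$ and (\ref{pop2}) give
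\[
4\alpha'-3\alpha\leq\langle\rho_0,\Pi_1\rangle-\Tr(\rho_0\Pi)\leq o(1).
\]
So $\alpha,\alpha'\to0$, and $\|\Pi_1-\Pi\|_\varphi^2\leq\alpha+\alpha'+\epsilon\to0$.

Thus Lemma \ref{round} applies to $v:=\pi(wP)$. It yields $v'\approx v$, which is a qubit process on $\cG$ whose environment consists of $\cP$, $\cB$ and one more qubit. By Lemma \ref{rigid}(i),
\[
\Pi\pi(w)\Pi\approx\Pi_1\pi(w)\Pi_1=v\approx v',\qquad \pi(P)\approx v'^*v' .
\]
Both $\pm\hat C$ and $\rho_0$ are bounded by constant multiples of $\gamma$, so we may substitute these relations into (\ref{coh}) and (\ref{pop}). With brackets referring to the new environment, the result is
\[
\re\langle C,v'\rangle\geq c-o(1),\qquad \langle B,v'^*v'\rangle\leq b+o(1),
\]
where we used $\langle\gamma_\cG,v'^*v'\rangle=1/(1+\lambda)$. Hence $F(v')\leq o(1)$, which contradicts Lemma \ref{ladder}(c).
\end{proof}

\section{Further consequences for the conversion order}

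Theorems \ref{old} and \ref{main} together leave no intermediate case. By a \emph{computable family of second laws} for $\tl O$ we mean real functions $f_1,f_2,\dots$ of objects with two properties: one algorithm evaluates $f_i(O)$ to any requested accuracy, and $O\geq\tl O$ holds if and only if $f_i(O)\geq f_i(\tl O)$ for all $i$.

\begin{Corollary}\label{dich}
For a target $\tl O$ of full rank with algebraic entries, the following are equivalent:
\begin{enumerate}
\item $\tl\rho$ is stationary.
\item For all $O$, the existence of an admissible channel with $G(\rho)=\tl\rho$ implies $O\geq\tl O$.
\item There is an algorithm which decides $O\geq\tl O$.
\item There is a computable family of second laws for $\tl O$.
\end{enumerate}
\end{Corollary}

\begin{proof}
1 $\Rightarrow$ 2 is Theorem \ref{old}.

2 $\Rightarrow$ 3: Covariance is equivalent to $G(\gamma z\gamma^{-1})=\tl\gamma G(z)\tl\gamma^{-1}$ for all $z$. So the existence of $G$ is a first-order statement.

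3 $\Rightarrow$ 4: Take the indicator function of $O\geq\tl O$.

4 $\Rightarrow$ 1: Suppose that $\tl\rho$ is not stationary. Run $M$, and in parallel search for an $i$ and an accuracy that certify $f_i(O_M)<f_i(\tl O)$. By Theorem \ref{main}, exactly one of the two computations stops. This decides the halting problem.
\end{proof}

Algebraic entries were needed only to make the construction effective. Applying it to one fixed non-halting machine shows that 1 and 2 are equivalent for every target of full rank.

The corollary also applies to cooling itself. Whether a resource can cool a qubit to a given positive temperature is decidable \cite{J}. Suppose that the same process must also deliver a clock, that is, a second, uncorrelated qubit in a prescribed coherent state of full rank. The joint target is not stationary, so the question becomes undecidable.

\section{Comparison with the known second laws}

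The closest earlier result is the qutrit counterexample of Ding, Ding and Hu \cite{DDH}. It shows that statement 2 of Corollary \ref{dich} fails for some target. We find that it fails for every coherent target of full rank, including qubits, for which it does hold when the resource is also a qubit \cite{CSHO}. A counterexample leaves open that further inequalities complete the theory. Statement 4 excludes this, even for infinitely many inequalities. In particular, no computable hierarchy of semidefinite relaxations converges to the conversion order. The conditions of \cite{Gour} hold for all our resources $O_M$, by Theorem \ref{main}(a).

Scandi and Surace \cite{SS} proved undecidability for general resource theories, in which the free operations are part of the input. Here the operations, the temperature and the target are all fixed. Datta, Ganardi, Kondra and Streltsov \cite{DG} ruled out finite complete sets of continuous faithful monotones for a large class of theories. That obstruction is topological and does not concern decidability.

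For vanishing Hamiltonians, Haagerup and Musat \cite{HM} related the implementation of \emph{channels} with a maximally mixed environment to Connes' embedding problem. In that setting the conversion of \emph{states} is just majorization. It takes nonzero energy gaps to make the difficulty visible in a single pair of states, and they enter through the inequality $\theta^2\lambda<1$.

There is no conflict with the simple laws for correlated catalysts \cite{ST} or for asymptotic rates \cite{YIS}. Theorem \ref{main} shows that these have no computable counterpart for one copy without a catalyst.

\section{How large must the environment be?}

The proof of Theorem \ref{old} in \cite{J} uses explicit environments, built from copies of the two systems. Finite baths were studied further in \cite{SM}. For coherent targets nothing comparable is possible.

\begin{Corollary}
Let $\tl O$ and $\delta$ be as in Theorem \ref{main}. There is no computable function $N$ with the following property: whenever $\tl\rho$ is an output of an object on $\cH$, an environment of dimension at most $N(\dim\cH)$ suffices to produce an output at distance less than $\delta$ from $\tl\rho$.
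\end{Corollary}

\begin{proof}
For a bounded dimension, the existence of a state $\tau>0$ and a unitary commuting with $\gamma\otimes\tau\otimes\tl\gamma$ that achieve this distance is a first-order statement. Applied to $O_M$, it would decide whether $M$ halts.
\end{proof}

\section{Conclusions}

Among targets of full rank, the theorem of Janzing, Wocjan, Zeier, Geiss and Beth covers exactly those for which a computable criterion exists. For a stationary target, the environment can imitate every admissible channel. As soon as the target has any coherence, preparing it can force the environment to contain an almost perfect strategy for a nonlocal game. This happens at a fixed accuracy and with a bounded number of energy levels.

The result has limits. The constant $\delta$ depends on the target, and we have not estimated it. The degeneracies of the resource grow with the machine, so nothing is claimed about resources of a fixed dimension. For targets that are not of full rank we have only Theorem \ref{pure}, which leaves the balanced superposition $\vartheta=\pi/4$ open.

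\section{Appendix}

The proof of Lemma \ref{eqs} rests on two published results.

\medskip\noindent
{\bf Nonlocal games} (\cite{MIP}; see also \cite{BCV}). An algorithm maps $M$ to a finite two-player game. The game has a rational distribution $\mu$ on question pairs $(x,y)$, an answer set $S$, and sets $S_{xy}\subseteq S\times S$ of winning answers. We take the question sets of the two players to be disjoint. If $M$ halts, there is a perfect projective, consistent and commuting strategy. That is, there are projective measurements $\{\mathsf P^x_a\}_{a\in S}$ on some $\C^n$, one for each question, such that for $\mu(x,y)>0$ the projections $\mathsf P^x_a,\mathsf P^y_b$ commute and have product zero unless $(a,b)\in S_{xy}$. If $M$ does not halt, every finite dimensional entangled strategy wins with probability at most $1/2$.

\medskip\noindent
{\bf Quantum expanders} \cite{Ha}. There are constants $k$ and $\nu>0$ such that every $M_m$ contains unitaries $g_1,\dots,g_k$ with
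\begin{equation}\label{exp}
\sum_l\|[g_l,z]\|_2^2\geq\nu\,\|z-\tr z\|_2^2\qquad(z\in M_m).
\end{equation}
Random unitaries work for all large $m$, and clock and shift matrices for the finitely many others. After halving $\nu$, algebraic $g_l$ can be found by search. Being an inequality between quadratic forms, (\ref{exp}) persists after tensoring with any tracial algebra, with $\tr z$ replaced by the normalized partial trace over $M_m$.

\medskip
We encode measurements by long codes and decode them by Fourier analysis. This method is due to \cite{BGS,Has} and was used with entangled provers in \cite{TV}. Equations of the form $eAe=0$ are familiar from quantum independent sets, whose undecidability is studied in \cite{MSSV}. What we need in addition is a bounded number of bounded equations.

\begin{proof}[Proof of Lemma \ref{eqs}]
\emph{Construction.} Draw $(x,y)$ from $\mu$. Then draw, uniformly and independently, $\zeta\in\{\pm1\}^{S_{xy}}$, two vectors $s,t\in\{\pm1\}^S$, and an assignment of each element of $S_{xy}$ to one of three sets $T_1,T_2,T_3$. All probabilities are rational, so these data are a function of a uniform element $\xi$ of a finite set $\Omega$. Let $\zeta^T$ be $\zeta$ with the signs on $T$ reversed. Define eight labels depending on $\xi$:
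\begin{align*}
f_1&=(xy,\zeta),& f_{1+l}&=(xy,\zeta^{T_l})\quad(l=1,2,3),\\
f_5&=(x,s),& f_6&=\big(xy,(\zeta_{ab}s_a)_{ab}\big),\\
f_7&=(y,t),& f_8&=\big(xy,(\zeta_{ab}t_b)_{ab}\big).
\end{align*}
Let $\Sigma$ be the group of signed permutation matrices on $\C^8\otimes\C^\Omega$ whose permutation preserves the function $(i,\xi)\mapsto f_i(\xi)$. Its commutant consists of the diagonal matrices whose entry at $(i,\xi)$ depends only on $f_i(\xi)$.

Put $\C^D:=\C^\Sigma\otimes\C^\Omega$, and let $g_1,\dots,g_k$ be an expander on $\C^\Sigma$. Regard $K:=\sum_{g\in\Sigma}\kb gg\otimes g$ as an $8\times8$ matrix with entries $K_{ij}\in M_D$. For $u_1,\dots,u_8\in M_D\otimes\cN$ consider the relations
\begin{gather}
u_i^*=u_i,\qquad u_i^*g_l=g_lu_i,\qquad u_i^*K_{ij}=K_{ij}u_j,\label{rel1}\\
u_1=u_2+u_3+u_4,\qquad u_1^*u_5=u_6,\qquad u_1^*u_7=u_8.\label{rel2}
\end{gather}
Their number is a constant. With $u_0:=1$, each has the form $\sum_{i,j=0}^8u_i^*Y_{ij}u_j=0$, where $Y\in M_9\otimes M_D$ has blocks of norm at most $1$ and $Y_{ii}=0$. Let $A_1,\dots,A_r$ be the Hermitian and anti-Hermitian parts $(Y+Y^*)/2$ and $(Y-Y^*)/2\mathrm i$ of all these $Y$, together with the nine matrices $(\kb ii-1/9)\otimes1$, all divided by $9$. They are traceless and have norm at most $1$.

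\emph{Part (a).} Put
\[
W(x,s):=\sum_as_a\mathsf P^x_a,\qquad W(xy,\zeta):=\sum_{(a,b)\in S_{xy}}\zeta_{ab}\mathsf P^x_a\mathsf P^y_b,
\]
and define $W(y,t)$ like $W(x,s)$. These are Hermitian unitaries. The operators
\begin{equation}\label{form}
u_i=1\otimes\bigoplus_{\xi\in\Omega}W(f_i(\xi))
\end{equation}
satisfy (\ref{rel1}). They satisfy (\ref{rel2}) because $\zeta^{T_1}+\zeta^{T_2}+\zeta^{T_3}=\zeta$ and the two measurements commute. The block matrix $e:=\frac19(u_iu_j^*)_{i,j=0}^8$ is then a projection with $\tr e=1/9$ and $eA_ie=0$ for all $i$.

\emph{Part (b).} Suppose there is a sequence of non-halting machines and projections $e$ with $\tr e\to1/9$ and $eA_ie\approx0$. Here $\approx$ refers to $\|\cdot\|_2$. Let $e_{ij}\in M_D\otimes\cN$ be the blocks of $e$.

The last nine equations give $e_{ji}e_{il}\approx e_{jl}/9$ for all $i,j,l$. Hence
\[
\tr e_{ii}\approx9\tr(e_{i0}e_{0i})=9\tr(e_{0i}e_{i0})\approx\tr e_{00},
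\]
so $\tr(9e_{00})\approx9\tr e\approx1$. As $(9e_{00})^2\approx9e_{00}$, we get $9e_{00}\approx1$. Therefore $(9e_{i0})^*(9e_{i0})\approx1$. By polar decomposition there are unitaries $u_i\approx9e_{i0}$, with $u_0=1$. The $(0,0)$ blocks of the equations $eYe\approx0$ say that (\ref{rel1}) and (\ref{rel2}) hold with $\approx$.

By (\ref{exp}) and the first two relations in (\ref{rel1}), $u_i\approx1\otimes u_i'$ for Hermitian contractions $u_i'\in M_{|\Omega|}\otimes\cN$. Put $u':=\bigoplus_iu_i'$. The third relation gives $\E_{g\in\Sigma}\|[u',g]\|_2^2\to0$. So $u'\approx\E_g\,gu'g^*$, and this average commutes with $\Sigma$. We may therefore assume that the $u_i$ have the form (\ref{form}) with Hermitian contractions $W(\cdot)\in\cN$. We still have $\|u_1\|_2\to1$, and (\ref{rel2}) still holds with $\approx$.

Expand $W(xy,\zeta)=\sum_{I\subseteq S_{xy}}W_{xy,I}\prod_{m\in I}\zeta_m$. Write $W_{xy,ab}$ for the coefficient of $\zeta_{ab}$, and $W_{x,a}$, $W_{y,b}$ for the coefficients of $s_a$, $t_b$ in $W(x,s)$, $W(y,t)$. All coefficients are Hermitian contractions. By Parseval's identity, the squared defect of the first relation in (\ref{rel2}) is $\E_\mu\sum_I\Lambda_I\|W_{xy,I}\|_2^2$, where
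\[
\Lambda_I=\E\Big(\sum_{l=1}^3(-1)^{|I\cap T_l|}-1\Big)^2=4+6\Big(-\frac13\Big)^{|I|}-6\Big(\frac13\Big)^{|I|}.
\]
This is at least $3$ unless $|I|=1$. Since $\E_\mu\sum_I\|W_{xy,I}\|_2^2=\|u_1\|_2^2\to1$, we conclude
\begin{equation}\label{one}
\E_\mu\sum_{(a,b)\in S_{xy}}\|W_{xy,ab}\|_2^2\to1 .
\end{equation}
In the defect of the second relation, the coefficient of $\zeta_{ab}s_a$ is $W_{xy,ab}W_{x,a}-W_{xy,ab}$. In the defect of the third, the coefficient of $\zeta_{ab}t_b$ is $W_{xy,ab}W_{y,b}-W_{xy,ab}$. Bessel's inequality and the triangle inequality give
\[
\E_\mu\sum_{(a,b)\in S_{xy}}\|W_{xy,ab}W_{x,a}W_{y,b}-W_{xy,ab}\|_2^2\to0 .
\]
Together with (\ref{one}) and $\|W_{xy,ab}\|\leq1$, this implies
\[
\E_\mu\sum_{(a,b)\in S_{xy}}\tr\big(W_{x,a}^2W_{y,b}^2\big)
=\E_\mu\sum_{(a,b)\in S_{xy}}\|W_{x,a}W_{y,b}\|_2^2\geq1-o(1).
\]
Parseval's identity also gives $\sum_aW_{x,a}^2\leq\E_sW(x,s)^2\leq1$, and likewise for $y$. So the operators $W_{x,a}^2$ and $W_{y,b}^2$ can be enlarged to POVMs, which can only increase the left side. The trace of $\cN$ is a convex combination of normalized traces on matrix blocks. On each block, the left side is the winning probability of players who share a maximally entangled state, the second player using the transposed operators. It is therefore at most $1/2$, a contradiction.
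\end{proof}

\begin{thebibliography}{99}
\bibitem{J} D. Janzing, P. Wocjan, R. Zeier, R. Geiss, and Th. Beth, Thermodynamic cost of reliability and low temperatures: tightening Landauer's principle and the Second Law, Int. J. Theor. Phys. 39, 2717 (2000), e-print quant-ph/0002048.
\bibitem{HO} M. Horodecki and J. Oppenheim, Fundamental limitations for quantum and nanoscale thermodynamics, Nat. Commun. 4, 2059 (2013).
\bibitem{BH} F. Brand\~ao, M. Horodecki, N. Ng, J. Oppenheim, and S. Wehner, The second laws of quantum thermodynamics, Proc. Natl. Acad. Sci. 112, 3275 (2015).
\bibitem{WG} H. Wilming and R. Gallego, Third law of thermodynamics as a single inequality, Phys. Rev. X 7, 041033 (2017).
\bibitem{LB} P. Lipka-Bartosik, C. Chubb, J. Renes, M. Tomamichel, and K. Korzekwa, Quantum dichotomies and coherent thermodynamics beyond first-order asymptotics, PRX Quantum 5, 020335 (2024).
\bibitem{WRTT} K. Watanabe, B. Regula, M. Tomamichel, and R. Takagi, Reliability of asymptotic work extraction, arXiv:2606.06318.
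\bibitem{LKJR} M. Lostaglio, K. Korzekwa, D. Jennings, and T. Rudolph, Quantum coherence, time-translation symmetry, and thermodynamics, Phys. Rev. X 5, 021001 (2015).
\bibitem{CSHO} P. \'Cwikli\'nski, M. Studzi\'nski, M. Horodecki, and J. Oppenheim, Limitations on the evolution of quantum coherences, Phys. Rev. Lett. 115, 210403 (2015).
\bibitem{Gour} G. Gour, D. Jennings, F. Buscemi, R. Duan, and I. Marvian, Quantum majorization and a complete set of entropic conditions for quantum thermodynamics, Nat. Commun. 9, 5352 (2018).
\bibitem{DDH} Y. Ding, F. Ding, and X. Hu, Exploring the gap between thermal operations and enhanced thermal operations, Phys. Rev. A 103, 052214 (2021).
\bibitem{CS} P. \'Cwikli\'nski and M. Studzi\'nski, Limitations on joint coherence transfer in quantum thermodynamics, arXiv:2608.11872.
\bibitem{Al} R. Alexander, Gibbs-preserving covariant maps requiring large amounts of free energy, arXiv:2612.02405.
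\bibitem{ST} N. Shiraishi and R. Takagi, Recovery of the second law in fully quantum thermodynamics, arXiv:2510.05642.
\bibitem{YIS} T. Yamanouchi, F. Ishii, and N. Shiraishi, Asymptotic decoupling of thermodynamics and quantum theory in quantum thermodynamics, arXiv:2612.30030. The same rate was obtained independently by Y. Mitsuhashi and H. Tajima.
\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, $\mathrm{MIP}^*=\mathrm{RE}$, arXiv:2001.04383.
\bibitem{Ta} A. Tarski, A decision method for elementary algebra and geometry, University of California Press, Berkeley 1951.
\bibitem{KI} M. Koashi and N. Imoto, Operations that do not disturb partially known quantum states, Phys. Rev. A 66, 022318 (2002).
\bibitem{MS} I. Marvian and R. Spekkens, Modes of asymmetry, Phys. Rev. A 90, 062110 (2014).
\bibitem{SS} M. Scandi and J. Surace, Undecidability in resource theory: can you tell theories apart?, arXiv:2105.09341.
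\bibitem{DG} C. Datta, R. Ganardi, T. Kondra, and A. Streltsov, Is there a finite complete set of monotones in any quantum resource theory?, arXiv:2212.02473.
\bibitem{HM} U. Haagerup and M. Musat, An asymptotic property of factorizable completely positive maps and the Connes embedding problem, Commun. Math. Phys. 338, 721 (2015).
\bibitem{SM} J. Scharlau and M. M\"uller, Quantum Horn's lemma, finite heat baths, and the third law of thermodynamics, Quantum 2, 54 (2018).
\bibitem{BCV} L. Bowen, M. Chapman, and T. Vidick, The Aldous--Lyons conjecture II: undecidability, arXiv:2501.00173.
\bibitem{Ha} M. Hastings, Random unitaries give quantum expanders, Phys. Rev. A 76, 032315 (2007).
\bibitem{BGS} M. Bellare, O. Goldreich, and M. Sudan, Free bits, PCPs, and nonapproximability -- towards tight results, SIAM J. Comput. 27, 804 (1998).
\bibitem{Has} J. H{\aa}stad, Some optimal inapproximability results, J. ACM 48, 798 (2001).
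\bibitem{TV} A. Taller and T. Vidick, Approximating the quantum value of an LCS game is RE-hard, preprint (2025).
\bibitem{MSSV} L. Man\v{c}inska, P. Spaas, T. Spirig, and M. Vernooij, Gap-preserving reductions and RE-completeness of independent set games, preprint (2025).
\end{thebibliography}

\end{document}
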